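# The growth rates of reductive linear groups are well-ordered

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $d\ge2$. We prove that the exponential growth rates of all finite subsets of $\mathrm{GL}_d$, over all fields, that generate groups with reductive Zariski closure form a well-ordered set of order type $\omega^\omega$. This extends the well-ordering theorem of Fujiwara and Sela to higher rank lattices and to non-discrete groups. In particular, $\mathrm{SL}_n(\mathbb Z)$ has a generating set of minimal growth rate. We also prove uniform product set growth, and continuity of the growth rate, for linear groups with trivial amenable radical.

## 1. Introduction

For a finite subset $S$ of a group, put
$$e(S)=\lim_n|S^n|^{1/n}=\inf_n|S^n|^{1/n}.$$
We always assume $1\in S$, which does not affect $e(S)$. We do not assume $S=S^{-1}$. For a finitely generated group $\Gamma$, let $\xi(\Gamma)$ be the set of growth rates of its finite symmetric generating sets.

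### Previous results

Fujiwara and Sela [FS] proved that $\xi(\Gamma)$ is well-ordered when $\Gamma$ is hyperbolic. In particular its infimum is attained, which answered a question of de la Harpe. They showed that the order type is $\omega^\omega$ for non-abelian free groups, and remarked that hyperbolicity is probably not necessary.

Fujiwara [F] extended well-ordering to equationally Noetherian groups with suitable acylindrical actions on hyperbolic spaces, including rank one lattices. Kerr [Ke] applied this to many subgroups of right-angled Artin groups. See [L] for a survey. These results treat one ambient group at a time, and they need an action on a hyperbolic space. To my knowledge the problem was open for higher rank lattices such as $\mathrm{SL}_3(\mathbb Z)$, as was the existence of a minimal growth rate.

For linear groups that are not virtually solvable, the known results are lower bounds. Eskin, Mozes and Oh [EMO] and Breuillard and Gelander [BG] proved uniform exponential growth. Breuillard [B1, B2] obtained a lower bound depending only on the dimension. Estimates of the form $|S^n|\ge(\alpha|S|)^{\beta n}$ were known under negative curvature hypotheses [DS, F, Ke, WY].

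### New results

Zariski closures are taken over an algebraic closure. Reductive groups need not be connected.

**Theorem A.** *Fix $d\ge2$. Let $E_d$ be the set of numbers $e(S)$, where $K$ is any field and $S\subset \mathrm{GL}_d(K)$ is any finite set generating a group with reductive Zariski closure. Then $E_d$ is well-ordered, of order type $\omega^\omega$.*

Finite kernels do not change growth rates, so Borel's density theorem gives the following.

**Corollary.** *Let $G$ be a connected semisimple Lie group with finite centre and no compact factors. The union of the sets $\xi(\Gamma)$ over all lattices $\Gamma<G$ is well-ordered. In particular, every lattice has a generating set of minimal growth rate.*

Theorem A also covers the fundamental groups of all finite volume hyperbolic $n$-manifolds simultaneously, and all finitely generated subgroups of $\mathrm U(d)$. It follows from two uniform estimates.

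**Theorem B.** *Let $K$ be a field. Let $S\subset\mathrm{GL}_d(K)$ be a finite set generating a group with no nontrivial virtually solvable normal subgroup.*

*(a) There is $c=c(d)>0$ such that $|S^n|\ge|S|^{cn}$ for all $n\ge1$.*

*(b) For all $m$ and $\varepsilon>0$ there is $n_0=n_0(d,m,\varepsilon)$ such that, if $|S|\le m$ and $n\ge n_0$, then*
$$0\le\tfrac1n\log|S^n|-\log e(S)\le\varepsilon .$$

By (b), if such groups converge in the space of marked groups, with $d$ fixed, their growth rates converge to that of the limit. For a single group we get a sharper error term.

**Theorem C.** *If a finite set $S\subset \mathrm{GL}_d(K)$ generates a group with reductive Zariski closure, there is a constant $C_S$ such that*
$$e(S)^n\le|S^n|\le C_S\,n^{C_S}e(S)^n\qquad(n\ge1).$$

Section 8 shows that Theorem A fails without reductivity, already for $d=2$. We do not decide whether $\xi(\Gamma)$ is well-ordered for each individual non-reductive linear group. We also do not study how many generating sets have a given growth rate.

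### Method

Kapovich [Ka] studies non-faithful representations in rank one by placing arc stabilizers inside algebraic hulls. Chains of hulls stabilize for dimension reasons, and a stabilized hull is normalized by the whole group. We apply this idea in Section 5 to coarse stabilizers of long segments, with distance measured at all places of a field at once. It replaces acylindricity.

Concatenating words with separators, and bounding the ordinal by a dimension, are ideas from [FS]. Lemma 6 is an averaged adelic form of the generic product arguments of Abels–Margulis–Soifer [AMS] and Quint [Q]. Uniformity over number fields comes from the following theorem.

**Height gap** (Breuillard [B1, Corollary 1.7]). *For each $n$ there are $N(n)$ and $\epsilon(n)>0$ with the following property. If a finite set $1\in F\subset\mathrm{GL}_n(\overline{\mathbb Q})$ generates a group that is not virtually solvable, then some element of $F^{N(n)}$ has an eigenvalue of absolute logarithmic Weil height greater than $\epsilon(n)$.*

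## 2. Reduction and notation

Call a finite set $S\ni1$ **$q$-admissible** if $\Gamma=\langle S\rangle$ has a normal subgroup $\Gamma_0$ of index at most $q$ that is isomorphic to a Zariski dense subgroup of $H/Z$. Here $H$ is the group of points of a nontrivial connected, simply connected semisimple group of dimension at most $q$ over an algebraically closed field $\Omega$, and $Z$ is its centre.

**Lemma 1.** *Let $S\subset\mathrm{GL}_d(K)$ be finite. Then $\Gamma=\langle S\rangle$ has a quotient, with virtually solvable kernel, in which the image $\bar S$ is either $\{1\}$ or $q(d)$-admissible. If the Zariski closure of $\Gamma$ is reductive, then $|S^n|/|\bar S^n|$ is bounded by a polynomial in $n$.*

*Proof.* Let $G$ be the Zariski closure. Let $H$ be the simply connected cover of $G^\circ$ modulo its solvable radical. Conjugation gives a map $G\to\operatorname{Aut}(H)$; call its kernel $G_1$. Then $G_1\cap G^\circ$ is solvable, and $G^\circ$ maps onto $H/Z$, which has index at most $d!$ in $\operatorname{Aut}(H)$. So $\bar\Gamma=\Gamma/(\Gamma\cap G_1)$ is the required quotient.

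If $G$ is reductive, then $G_1\cap[G^\circ,G^\circ]$ is finite. Hence $\Gamma\to\bar\Gamma\times G/[G^\circ,G^\circ]$ has finite kernel. The image in the second factor is virtually abelian, so it has polynomial growth. ∎

In Sections 2–6, $S$ is $q$-admissible. **The letters $C,c$ denote positive constants depending only on $q$.** Further dependence is shown by a parameter, as in $C_\eta$. Constants may change from line to line, and are integers when used as exponents.

Choose a transversal $Q\subset S^q$ for $\Gamma/\Gamma_0$ with $1\in Q$. Suppose that $a,b\in Q$, $s\in S$ and $asb^{-1}\in\Gamma_0$. Choose $b'\in Q$ with $bb'\in\Gamma_0$. Then
$$asb^{-1}=(asb')(bb')^{-1},\tag{1}$$
and both $asb'$ and $bb'$ lie in $S^{2q+1}\cap\Gamma_0$. By Schreier's lemma this set generates $\Gamma_0$. Let $\Sigma\subset H$ be its full preimage, and let $\Lambda=\langle\Sigma\rangle$, so that $\Lambda/Z=\Gamma_0$. The pigeonhole principle gives
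$$|S^{n+q}\cap\Gamma_0|\ge|S^n|/q.\tag{2}$$

### Representations

We use the standard theory of Chevalley groups [St]. Write $H=\prod_jH_j$ with each $H_j$ almost simple. Let $\omega_i$, $i\in I_j$, be the fundamental weights of $H_j$. Let $\rho_i:H\to \mathrm{SL}(V_i)$ be the irreducible representation with highest weight $\omega_i$ and highest weight vector $e_i$. Put $d_i=\dim V_i\le C$.

In characteristic zero, use a weight basis of the lattice generated by $e_i$ under the Kostant $\mathbb Z$-form. In characteristic $p$, use a weight basis over $\mathbb F_p$ of the irreducible quotient of the reduction of this lattice. For all but finitely many $p$ the reduction is already irreducible.

The $\rho_i$ identify $H$ with a closed subgroup of $\prod_i\mathrm{SL}(V_i)$. A *polynomial* on $H$ means a polynomial in these matrix entries. Each $H_j$ is cut out by integer polynomials from a finite list depending only on $q$. Indeed, by quantifier elimination the equations valid in characteristic zero remain valid for almost all $p$, and the other primes can be treated one at a time. By Burnside's theorem, $\rho_i(H)$ spans $\operatorname{End}V_i$.

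We need a form of escape from subvarieties [EMO].

**Lemma 2.** *For every $D$ there is a set of at most $C_D$ elements of $\Sigma^{C_D}$ such that every polynomial of degree at most $D$ vanishing on this set vanishes on $H$.*

*Proof.* Let $P_n$ be the space of polynomials of degree at most $D$ vanishing on $\Sigma^n$. These spaces decrease, and
$$P_{n+1}=\{f: f(s\,\cdot)\in P_n\text{ for all }s\in\Sigma\}.$$
So the sequence is constant from its first repetition, which occurs at some $n\le C_D$. The set $\bigcup_n\Sigma^n$ is Zariski dense, because a closed subsemigroup of an algebraic group is a group. Finally, at most $C_D$ of the evaluation conditions suffice to define $P_n$. ∎

## 3. Heights and the Cartan vector

Let $L$ be either $\overline{\mathbb Q}$, or an algebraic closure of $k(t)$ with $k$ algebraically closed. Put $\iota=1$ in the first case and $\iota=0$ in the second. The absolute height of a tuple $y$ over $L$ is
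$$h(y)=\sum_v w_v\log^+\max_a|y_a|_v .$$
The sum runs over the places of a finite extension of $\mathbb Q$ or $k(t)$ containing $y$, with the usual weights. In the second case the places are trivial on $k$. The archimedean places have total weight $\iota$.

We use the following elementary facts [BGu, Chapter 1].

- For $y\ne0$ and $n\in\mathbb Z$, $h(y^n)=|n|h(y)$. Also $h(yy')\le h(y)+h(y')$.
- The value of a fixed integer polynomial at a tuple $y$ has height $O(h(y)+\iota)$.
- The same bound holds for the roots of a nonzero polynomial whose coefficient tuple is $y$. By Cramer's rule, it holds for the solution of an invertible linear system of bounded size with coefficient tuple $y$.
- In the function field case, $h(y)=0$ only if all coordinates of $y$ lie in $k$.

**Lemma 3.** *Let $L\subset\Omega$. Let $Y(y,x)$ be a fixed Boolean combination of integer polynomial equations. Suppose that $y$ is a tuple over $L$ and that $Y(y,x)$ has a solution over $\Omega$. Then it has a solution $x'$ over $L$ with $h(x')\le C_Y(h(y)+\iota)$.*

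*Proof.* Quantifier elimination for algebraically closed fields is uniform in the characteristic. By induction we may therefore assume that $x$ is a single variable. Consider the polynomials $P$ occurring in $Y$ for which $P(y,\cdot)\ne0$. If the given solution is a root of one of them, it already has the required properties. Otherwise any element avoiding their roots is a solution, and we can take a root of unity. ∎

The next lemma is a variant, valid in every characteristic, of [B1, Proposition 1.1].

**Lemma 4.** *Fix $j$. After applying an automorphism of $H_j$, there are a field $L\subset\Omega$ as above and a number $\tau>0$ such that:*

1. *$\iota\le C\tau$;*
2. *for $s\in\Sigma$ and $i\in I_j$, the matrix $\rho_i(s)$ has entries in $L$ and height at most $C\tau$;*
3. *for some $u_j\in\Sigma^C$ and $i(j)\in I_j$, the largest height of an eigenvalue of $\rho_{i(j)}(u_j)$ equals $\tau$.*

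*Proof.* We work with projections to $H_j$ and indices $i\in I_j$. Let $D\ge1$ bound the degrees of the equations of $H_j$. Let $(x_a)$ be the tuple given by Lemma 2. The matrices $\rho_i(x_a)$ span $\operatorname{End}V_i$. Hence $\rho_i(g)$ is determined by the traces $\operatorname{tr}\rho_i(gx_a)$.

*Choice of $L$.* Suppose that some trace $t=\operatorname{tr}\rho_i(g)$, $g\in\Lambda$, is transcendental over the prime field. Extending $t$ to a transcendence basis, write $\Omega=\overline{k(t)}$, and take $L=\Omega$.

Otherwise all traces are algebraic, and the characteristic must be zero. Indeed, in characteristic $p$ the algebraic elements of a finitely generated field form a finite field, so the projection of $\Lambda$ would be finite. Take $L=\overline{\mathbb Q}$. It contains all eigenvalues, by Newton's identities.

Choose a bounded $r\ge\max_iN(d_i)$ such that $\Sigma^r$ contains all $x_ax_b$, $x_ax_bx_c$ and $sx_a$ with $s\in\Sigma$. Let $\tau$ be the largest height of an eigenvalue of any $\rho_i(g)$ with $g\in\Sigma^r$. This gives property 3. The traces of these matrices have height at most $C(\tau+\iota)$.

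*Choice of coordinates.* By Lemma 3 there is a tuple $(x_a')$ in $H_j(L)$, of height at most $C(\tau+\iota)$, whose double and triple products have the same traces in every $V_i$ as those of $(x_a)$.

The trace form on $\operatorname{End}V_i$ is nondegenerate. So equality of the double traces shows that $\rho_i(x_a)\mapsto\rho_i(x'_a)$ extends to a linear automorphism. Equality of the triple traces shows that it is multiplicative. By the Skolem–Noether theorem, $x'_a=\gamma x_a\gamma^{-1}$ for some $\gamma\in\prod_i\mathrm{GL}(V_i)$.

If $f$ is one of the equations of $H_j$, then $f(\gamma\,\cdot\,\gamma^{-1})$ vanishes on the $x_a$, and hence on $H_j$. Thus $\gamma H_j\gamma^{-1}\subset H_j$, with equality by dimension. Apply this automorphism. It preserves traces and eigenvalues.

Now $\rho_i(s)$ is determined by the linear equations prescribing $\operatorname{tr}\rho_i(sx'_a)$. So it has entries in $L$ and height at most $C(\tau+\iota)$.

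If $L=\overline{\mathbb Q}$, the height gap gives $\tau\ge c$. In the function field case $\tau>0$, since otherwise all entries, and hence $t$, would lie in $k$. Properties 1 and 2 follow. ∎

Apply Lemma 4 to each factor separately, obtaining $L_j$ and $\tau_j$. Put $h_j=h/\tau_j$ on $L_j$. Choose a number field or a function field of a curve $K_j\subset L_j$ such that $\Lambda$ projects into the Chevalley group $H_j(K_j)$. Give each place $v$ of $K_j$ the weight $\mu_v=w_v/\tau_j$.

From now on $v$ ranges over the disjoint union of these sets of places. Put $\iota_v=1$ if $v$ is archimedean and $\iota_v=0$ otherwise. Then
$$\sum_v\mu_v\iota_v\le C.\tag{3}$$

Let $v$ be a place of $K_j$ and let $i\in I_j$. If $v$ is non-archimedean, complete at $v$ and give $V_i$ the maximum norm. If $v$ is archimedean, extend scalars to $\mathbb C$ and use a fixed Hermitian norm invariant under the compact form, with $\|e_i\|=1$. In both cases the group over the complete field has Cartan and Iwasawa decompositions [St, §8]
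$$H_j=\mathcal K T^+\mathcal K=TU\mathcal K .$$
Here $\mathcal K$ acts isometrically on every $V_i$, $T$ is the split maximal torus, $U$ is generated by the positive root groups, and
$$T^+=\{t\in T:|\alpha(t)|_v\ge1\text{ for all roots }\alpha>0\}.$$
For $t\in T^+$, the operator norm of $\rho_i(t)$ is $|\omega_i(t)|_v$.

Define the **Cartan vector** and the **length** of $g\in\Lambda$ by
$$\kappa_{v,i}(g)=\log\|\rho_i(g)\|_v\ge0,\qquad \kappa(g)=(\kappa_{v,i}(g))_{v,i},\qquad \ell(g)=\|\kappa(g)\|,$$
where $\|y\|=\sum_{v,i}\mu_v|y_{v,i}|$. Only finitely many coordinates of $\kappa$ are not identically zero on $\Lambda$. Their number $\nu$ is *not* bounded in terms of $q$.

Each coordinate is subadditive. Since the opposition involution permutes the fundamental weights, $\ell(g^{-1})=\ell(g)$. It follows that
$$\|\kappa(ga)-\kappa(a)\|\le2\ell(g),\qquad\|\kappa(ag)-\kappa(a)\|\le2\ell(g).\tag{4}$$
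Lemma 4 and (3) give
$$\ell(s)\le C\quad(s\in\Sigma),\qquad h_j(\rho_i(g))\le\ell(g)+C\quad(g\in\Lambda,\ i\in I_j).\tag{5}$$

Define the **defect** of a product by
$$\delta(g_1,\dots,g_r)=\sum_k\ell(g_k)-\ell(g_1\cdots g_r)=\Big\|\sum_k\kappa(g_k)-\kappa(g_1\cdots g_r)\Big\|.\tag{6}$$
Multiplying consecutive arguments together does not increase the defect.

The centre acts on each $V_i$ by roots of unity, so $\kappa$, $\ell$ and $\delta$ descend to $\Gamma_0$. By (1) and (5), there is an integer $C_0=C_0(q)$ such that
$$\ell\le C_0n\quad\text{on}\quad\mathcal B_n:=\Gamma_0\cap QS^nQ^{-1}\qquad(n\ge1).\tag{7}$$

## 4. Two lemmas on products

The first lemma says that a factorization with small defect is coarsely determined by the Cartan vector of its first factor.

**Lemma 5.** *There is an integer $C_1=C_1(q)$ such that, whenever $ab=a'b'$ in $\Lambda$,*
$$\ell(a^{-1}a')\le C_1\big(\delta(a,b)+\delta(a',b')+\|\kappa(a)-\kappa(a')\|+1\big).$$

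*Proof.* Work at one place $v$ of $K_j$. Write $\kappa_i=\kappa_{v,i}$ and $\ell_v=\sum_{i\in I_j}\kappa_i$. Let $\delta_v,\delta_v'$ be the two defects computed with $\ell_v$.

Multiply $a,a'$ on the left by one element of $\mathcal K$, and $b,b'$ on the right by another, so that $ab=a'b'=t\in T^+$. Write $a=ynk$ with $y\in T$, $n\in U$ and $k\in\mathcal K$.

The vector $a^{-1}e_i=bt^{-1}e_i$ has norm $|\omega_i(y)|^{-1}$. Therefore
$$\log|\omega_i(y)|\ge\kappa_i(t)-\kappa_i(b)\ge\kappa_i(a)-\delta_v .$$
Let $e_i^*$ be the coordinate functional of $e_i$. From $e_i^*\circ a=\omega_i(y)\,e_i^*\circ nk$ we get
$$\log|\omega_i(y)|+\log\|e_i^*\circ n\|\le\kappa_i(a).$$
Since $\|e_i^*\circ n\|\ge1$, we conclude that
$$\big|\log|\omega_i(y)|-\kappa_i(a)\big|\le\delta_v,\qquad\log\|e_i^*\circ n\|\le\delta_v.\tag{8}$$

Write $n=\prod_{\alpha>0}x_\alpha(c_\alpha)$ in a fixed order, and let $X_\alpha$ be the Chevalley root vectors. Comparing weights gives
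$$e_i^*(nX_{-\alpha}e_i)=\langle\omega_i,\alpha^\vee\rangle c_\alpha+P_{i,\alpha},$$
where $P_{i,\alpha}$ is a fixed integer polynomial in the $c_\beta$ with $\beta$ of smaller root height than $\alpha$.

Every coroot is Weyl conjugate to a simple coroot, so the integers $\langle\omega_i,\alpha^\vee\rangle$, $i\in I_j$, have greatest common divisor $1$. By induction on root height, each $c_\alpha$ is a fixed integer polynomial in the numbers $e_i^*(nX_{-\beta}e_i)$. Thus (8) gives
$$\ell_v(n)\le C(\delta_v+\iota_v).$$

The same estimates hold for $a'=y'n'k'$. Every weight is an integer combination of the $\omega_i$, so (8) also gives
$$\ell_v(y^{-1}y')\le C\Big(\delta_v+\delta_v'+\sum_i|\kappa_i(a)-\kappa_i(a')|\Big).$$
Now use $a^{-1}a'=k^{-1}n^{-1}(y^{-1}y')n'k'$, sum over $v$ with weights $\mu_v$, and apply (3). ∎

The second lemma says that inserting a short element makes the defect small.

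**Lemma 6.** *Let $0<\eta\le1$. Let $f$ be a polynomial of degree at most $\max_i d_i$ that does not vanish identically on $H$. There is a set $F\subset\Sigma^{C_\eta}$ such that:*

1. *$|F|\le C_\eta$, and every $s\in F$ satisfies $f(s)\ne0$ and $\ell(s)\le C_\eta$;*
2. *for all $a,b\in\Lambda$, some $s\in F$ satisfies $\delta(a,s,b)\le\eta\,\ell(a)+C_\eta$.*

*If the constants are allowed to depend on $S$, this also holds with $\eta=0$.*

*Proof.* Put $D=\max_i d_i^2$ and $R=\lceil2D/\eta\rceil$. Choose $F$ of cardinality $R$ so that $f$ is nonzero at each point of $F$ and, for every $i$, any $d_i^2$ elements of $F$ map to a basis of $\operatorname{End}V_i$. To do this, choose the elements successively. Each must avoid the zeros of $f$ and at most $C_\eta$ hyperplanes, none of which contains $H$. Since $H$ is irreducible, Lemma 2 applies to the product of their equations. So we may take $F\subset\Sigma^{C_\eta}$, and property 1 holds.

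Express the matrix units in each of these bases. By (5) and Cramer's rule, the tuple of all coefficients obtained for $i\in I_j$ has $h_j$-height at most $C_\eta$. For any matrices $A,B$ we have
$$\|A\|_v\|B\|_v\le e^{C\iota_v}\max_E\|AEB\|_v,$$
where $E$ runs over the matrix units.

Hence there are numbers $\epsilon_v\ge0$, independent of $a$ and $b$, with $\sum_v\mu_v\epsilon_v\le C_\eta$ and the following property. For each $(v,i)$, among any $d_i^2$ elements of $F$ there is an $s$ with
$$\kappa_{v,i}(a)+\kappa_{v,i}(b)-\kappa_{v,i}(asb)\le\epsilon_v.\tag{9}$$
So, for each $(v,i)$, fewer than $D$ elements of $F$ violate (9).

For every $s$, subadditivity bounds the left side of (9) by $\kappa_{v,i}(a)+\kappa_{v,i}(a^{-1})+\kappa_{v,i}(s^{-1})$. Summing over $(v,i)$ and averaging over $F$ gives
$$\frac1R\sum_{s\in F}\delta(a,s,b)\le\frac{2D}{R}\ell(a)+C_\eta .$$
This proves property 2.

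For the last assertion take $R>\nu D$. Then some $s\in F$ satisfies (9) in every coordinate. ∎

## 5. Hulls and rigid elements

We first place the coarse stabilizer of a long segment in a proper algebraic subgroup.

**Lemma 7.** *For each $j$ there is a subspace $0\ne W_j\subsetneq V_{i(j)}$ with the following property. If $g\in\Lambda$ and*
$$1+\ell(g)+\ell(u_j^{-n}gu_j^n)\le cn,$$
*then $g$ preserves $W_j$.*

*Proof.* Write $\rho=\rho_{i(j)}$, $u=u_j$ and $D=d_{i(j)}$. Some eigenvalue $\lambda$ of $\rho(u)$ has $h_j(\lambda)=1$. Since the determinant is $1$, we have $\lambda^D=\prod_{\lambda'}(\lambda/\lambda')$, where the eigenvalues $\lambda'$ are counted with multiplicity. So some ratio satisfies $h_j(\lambda/\lambda')\ge1$.

Join two eigenvalues by an edge if their ratio has $h_j$-height less than $1/D$. By the triangle inequality this graph is disconnected. Let $W_j$ be the sum of the generalized eigenspaces belonging to one component.

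Let $\Phi(X)=\rho(u)^{-1}X\rho(u)$. Suppose that $g$ does not preserve $W_j$. Then $\rho(g)$ has a nonzero component in a generalized eigenspace of $\Phi$ whose eigenvalue $\alpha$ satisfies $h_j(\alpha)\ge1/D$. Hence there is a monic divisor $P$ of the characteristic polynomial of $\Phi$ such that $Y=P(\Phi)\rho(g)$ is a nonzero $\alpha$-eigenvector.

The operator $P(\Phi)$ has $h_j$-height at most $C$, and
$$\alpha^nY=P(\Phi)\rho(u^{-n}gu^n).$$
Compare a nonzero entry of $Y$ with the same entry of $\alpha^nY$. By (5),
$$n/D\le h_j(\alpha^n)\le C\big(1+\ell(g)+\ell(u^{-n}gu^n)\big).$$
This contradicts the hypothesis if $c$ is small enough. ∎

We now concatenate such segments until their common hull stabilizes.

**Proposition 8.** *For every integer $M\ge1$ there is $z\in\Sigma^{CM}$ such that, for $g\in\Lambda$,*
$$\ell(g)\le M\ \text{ and }\ \ell(z^{-1}gz)\le M\quad\Longrightarrow\quad g\in Z.$$

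*Proof.* Fix a list $j_1,\dots,j_r$ in which each $j$ occurs $d_{i(j)}^2$ times. Thus $r\le C$. Parameters $\eta$ and $n$ will be chosen at the end. We construct
$$z_0=1,\qquad p_l=z_{l-1}s_l,\qquad z_l=p_lu_{j_l}^n,\qquad z=z_r .$$
The *hull* at stage $l$ in the factor $j$ is the algebra
$$\mathcal A_j(l)=\{X\in\operatorname{End}V_{i(j)}: X\text{ preserves }p_kW_j\text{ whenever }k\le l\text{ and }j_k=j\}.$$
Call it *stable* if all its elements preserve $\gamma W_j$ for every $\gamma\in H$. The hulls decrease with $l$, so a stable hull remains stable.

*Construction.* At step $l$, put $j=j_l$ and $\rho=\rho_{i(j)}$. If $\mathcal A_j(l-1)$ is stable, put $f=1$. Otherwise there are $X\in\mathcal A_j(l-1)$, $w\in W_j$ and a linear form $\phi$ vanishing on $W_j$ such that
$$f(s)=\phi\big(\rho(z_{l-1}s)^{-1}X\rho(z_{l-1}s)w\big)$$
is not identically zero on $H$. By the adjugate formula, $f$ is a polynomial of degree at most $d_{i(j)}$.

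Lemma 6 gives $s_l\in\Sigma^{C_\eta}$ with
$$f(s_l)\ne0,\qquad\delta(z_{l-1},s_l,u_j^n)\le\eta\,\ell(z_{l-1})+C_\eta .$$
In the unstable case $X\notin\mathcal A_j(l)$, so the dimension of the hull drops. It follows that every $\mathcal A_j(r)$ is stable.

Since $\ell(z_l)\le Cn+C_\eta$, adding the defects gives
$$\Delta:=\delta(s_1,u_{j_1}^n,\dots,s_r,u_{j_r}^n)\le C\eta n+C_\eta .$$

*Coarse stabilizers lie in the hulls.* Suppose that $g$ and $g'=z^{-1}gz$ have length at most $M$. Let $p$ be one of the prefixes $p_l$ or $z_l$, and write $z=pb$. Then $\delta(p,b)\le\Delta$. Both factorizations in
$$p\,(bg')=(gp)\,b$$
have defect at most $\Delta+2M$. By (4), $\|\kappa(gp)-\kappa(p)\|\le2M$. Lemma 5 gives $\ell(p^{-1}gp)\le C(\Delta+M)$. Hence, for all $l$,
$$1+\ell(p_l^{-1}gp_l)+\ell(z_l^{-1}gz_l)\le C\eta n+C_\eta M .$$

Let $c$ be the constant of Lemma 7. First fix $\eta$ so that $C\eta\le c/2$. Then take $n=\lceil2C_\eta M/c\rceil$. With these choices $z\in\Sigma^{CM}$, and Lemma 7 shows that $p_l^{-1}gp_l$ preserves $W_{j_l}$ for every $l$. So $\rho_{i(j)}(g)\in\mathcal A_j(r)$ for every $j$.

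By stability, the $H_j$-component of $g$ lies in
$$\bigcap_{\gamma\in H_j}\gamma\operatorname{Stab}_{H_j}(W_j)\gamma^{-1}.$$
This is a closed normal subgroup of $H_j$. It is proper because $V_{i(j)}$ is irreducible, and it is therefore central. ∎

## 6. Concatenation

From now on we work in $\Gamma_0=\Lambda/Z$.

**Proposition 9.** *There is $C_2=C_2(q)$, and for every $B\ge1$ there is an integer $M_B=M_B(q)$, with the following property. Let $M\ge M_B$ be an integer. Suppose that $A\subset S^r\cap\Gamma_0$ satisfies*
$$\ell(a)\le BM\quad(a\in A),\qquad\operatorname{diam}\kappa(A)\le M .$$
*Then*
$$|S^{(r+C_2M)k}|\ge(|A|/M_B)^k\qquad(k\ge1).$$
*If $M_B$ is replaced by a constant depending on $S$, the hypothesis $\ell(a)\le BM$ can be omitted.*

It is essential that $C_2$ does not depend on $B$.

*Proof.* Take $z$ from Proposition 8 with parameter $7C_1M$. Then $z\in S^{CM}$ and $\ell(z)\le CM$. Take $F$ from Lemma 6 with $f=1$ and a parameter $\eta$ to be chosen.

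By the pigeonhole principle, there is $s\in F$ such that at least $|A|/|F|$ elements $a\in A$ satisfy
$$\delta(a,s,z)\le\eta BM+C_\eta.$$
Let $A'$ be the set of the corresponding products $as$.

For $x\in A'$ and $w\in\Gamma_0$, choose $t=t(x,w)\in F$ with $\delta(xz,t,w)\le\eta\,\ell(xz)+C_\eta$. Put $y=tw$. Then
$$\delta(x,z,y)=\delta(x,z)+\delta(xz,y)\le\eta(2B+C)M+3C_\eta .$$
Choose $\eta$ so that $\eta(2B+C)\le1/2$. Then choose $M_B\ge\max(6C_\eta,C_\eta^2)$. Using (4), we obtain
$$\delta(x,z,y)\le M,\qquad\operatorname{diam}\kappa(A')\le2M,\qquad |F|^2\le M_B .$$

Suppose that two pairs $(x,w)$ and $(x',w')$ give the same product $xzy=x'zy'$. Lemma 5, applied to $x(zy)=x'(zy')$, gives
$$\ell(x^{-1}x')\le C_1(4M+1).$$
By (6), $\|\kappa(xz)-\kappa(x'z)\|\le4M$. So Lemma 5, applied to $(xz)y=(x'z)y'$, gives
$$\ell(z^{-1}x^{-1}x'z)\le C_1(6M+1).$$
By the choice of $z$, we have $x=x'$ in $\Gamma_0$.

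Thus the product $xz\,t(x,w)\,w$ determines $x$, and leaves at most $|F|$ possibilities for $w$. For every finite $W\subset\Gamma_0$ it follows that
$$|A'zFW|\ge|A||W|/|F|^2 .$$
Since $M\ge C_\eta$, we have $A'zF\subset S^{r+C_2M}$ with $C_2$ depending only on $q$. Iterating from $W=\{1\}$ proves the claim.

For the last assertion, run the same proof with $\eta=0$ in Lemma 6. ∎

## 7. Proofs of the theorems

We prove Theorem B for all $q$-admissible sets, with constants depending on $q$ in place of $d$. By Lemma 1 this is enough.

### Proof of Theorem B(a)

Let $M_1$ be the constant of Proposition 9 for $B=1$. Put $r=(qM_1)^2$ and $A=S^{r+q}\cap\Gamma_0$. Since $\Gamma$ is infinite,
$$|S^r|\ge\max(r,|S|)\ge\sqrt{r|S|}.$$
So (2) gives $|A|/M_1\ge|S|^{1/2}$.

By (7), Proposition 9 applies with $M=2C_0(r+q)$. Thus $|S^{Ck}|\ge|S|^{k/2}$ for all $k$. Together with $|S^n|\ge|S|$, this gives $|S^n|\ge|S|^{n/(4C)}$ for all $n\ge1$. ∎

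### Proof of Theorem B(b)

The dimension $\nu$ is unbounded, so we cannot apply the pigeonhole principle directly to Cartan vectors. Instead we find a scale at which the Cartan vector of a word is nearly determined by the multiset of its blocks.

Let $\theta$ be the reciprocal of a large integer, and put $J=\theta^{-2}$. Choose multiples
$$N_0\mid N_1\mid\dots\mid N_J=N$$
of $1/\theta$, depending only on $q,m,\theta$. We take $N_0$ sufficiently large, and then require
$$q^2(N_r+1)^{q^2m^{N_{r-1}}}\le e^{\theta N_r}\qquad(1\le r\le J).\tag{10}$$
Put $\beta=\frac1N\log|S^N|$.

*Step 1: choosing a scale.* For each $g\in S^N$ fix a word $g=s_1\cdots s_N$. Let $a_k\in Q$ represent the coset of $s_1\cdots s_k$, with $a_0=1$. Define the blocks
$$g[k,l]=a_ks_{k+1}\cdots s_la_l^{-1}\in\mathcal B_{l-k}.$$
Then $g[k,l]\,g[l,l']=g[k,l']$ and $g=g[0,N]a_N$. Put
$$\sigma_r(g)=\sum_{0\le k<N/N_r}\ell\big(g[kN_r,(k+1)N_r]\big).$$
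By (7) and subadditivity,
$$C_0N\ge\sigma_0(g)\ge\dots\ge\sigma_J(g)\ge0.$$
So for some $r\ge1$,
$$\sigma_{r-1}(g)-\sigma_r(g)\le C_0\theta^2N.\tag{11}$$
Fix an $r$ for which (11) holds for at least $|S^N|/J$ elements $g$. Write $n=N_r$ and $n'=N_{r-1}$.

*Step 2: many blocks have small defect.* Call $b\in\mathcal B_n$ *good* if it has a factorization
$$b=b_1\cdots b_{n/n'},\qquad b_k\in\mathcal B_{n'},\qquad\delta(b_1,\dots,b_{n/n'})\le C_0\theta n .$$
Let $\mathcal G$ be the set of good elements. It contains $1$.

If $g$ satisfies (11), at most $\theta N/n$ of its $N/n$ blocks of length $n$ are not good. The element $g$ is determined by these $N/n$ blocks and by $a_N$. Since $|\mathcal B_n|\le q^2m^n$,
$$|S^N|/J\le q\,2^{N/n}\,|\mathcal G|^{N/n}\,(q^2m^n)^{\theta N/n}.$$
For $N_0$ large this gives
$$\tfrac1n\log|\mathcal G|\ge\beta-\theta(\log m+1).$$

*Step 3: fixing the multiset.* To each $b\in\mathcal G$ attach the multiset $\{b_k\}$ of one such factorization, and a pair $a,a'\in Q$ with $b\in aS^na'^{-1}$. By (10) there are at most $e^{\theta n}$ possible labels. So some subset $A_0\subset\mathcal G$ has constant label and satisfies
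$$\tfrac1n\log|A_0|\ge\beta-\theta(\log m+2).$$
By (6), the Cartan vectors of its elements are all within $C_0\theta n$ of the same vector $\sum_k\kappa(b_k)$.

Choose $a''\in Q$ with $a'a''\in\Gamma_0$, and put
$$A=A_0a'a''\subset S^{n+2q}\cap\Gamma_0 .$$
We have $\ell(a'a'')\le C$. By (4) and (7), for $N_0$ large, Proposition 9 applies with $M=3C_0\theta n$ and $B=1/\theta$. We may also assume that $2q\le\theta n$ and $\log M_B\le\theta n$. Letting $k\to\infty$ in that proposition yields
$$(1+\theta+3C_0C_2\theta)\log e(S)\ge\beta-\theta(\log m+3).$$

Since $e(S)\le m$, a sufficiently small $\theta=\theta(q,m,\varepsilon)$ gives $\beta\le\log e(S)+\varepsilon/2$. Finally, $|S^k|\le|S^N|^{k/N}m^N$ for all $k$. This proves the assertion for $k\ge2N\log m/\varepsilon$. ∎

### Proof of Theorem A

By Lemma 1, every element of $E_d$ other than $1$ is the growth rate of a $q$-admissible set, with $q=q(d)$. By B(a), a bound on $e(S)$ bounds $|S|$. For well-ordering and the upper bound $\omega^\omega$, it therefore suffices to prove the following.

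> For each $m$, the growth rates of $q$-admissible sets of size at most $m$ form a well-ordered set of type less than $\omega^\omega$.

The group $H/Z$ acts faithfully by conjugation on $\bigoplus_i\operatorname{End}V_i$. Inducing from $\Gamma_0$ to $\Gamma$, we see that every group generated by a $q$-admissible set embeds in $\mathrm{GL}_D$ over some field, with $D=D(q)$.

Let $\mathcal X$ be the scheme $(\mathrm{GL}_D)^m$ over $\mathbb Z$. It is Noetherian and finite-dimensional. A point $x\in\mathcal X$ gives a set $S_x$ of at most $m$ matrices over its residue field. Put
$$f_n(x)=\tfrac1n\log|S_x^n|,\qquad f(x)=\inf_nf_n(x).$$
Let $X\subset\mathcal X$ be the set of points for which $S_x$ is $q$-admissible. The logarithms of the growth rates in question form the set $f(X)$.

**Claim.** *If $Y\subset\mathcal X$ is closed of dimension at most $k$, then $f(X\cap Y)$ is well-ordered, of type less than $\omega^{k+1}$.*

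We use induction, starting with the empty set at $k=-1$. The conclusion is preserved by finite unions, so we may assume that $Y$ is irreducible, with generic point $y$.

Equality of two words is a closed condition. Hence, for each $n$, we have $f_n\le f_n(y)$ on $Y$, with equality on a nonempty open set $O_n\subset Y$. In particular $f\le f(y)$ on $Y$.

Given $\varepsilon>0$, take $n$ from B(b). For $x\in X\cap O_n$,
$$f(x)\ge f_n(x)-\varepsilon=f_n(y)-\varepsilon\ge f(y)-\varepsilon .$$
So all values in $f(X\cap Y)$ below $f(y)-\varepsilon$ come from $Y\setminus O_n$, which has dimension at most $k-1$. By induction they form a well-ordered set of type less than $\omega^k$.

As $\varepsilon\to0$, these initial segments exhaust $f(X\cap Y)\setminus\{f(y)\}$. Thus $f(X\cap Y)$ is well-ordered, of type at most $\omega^k+1$. This proves the claim, and we apply it to $Y=\mathcal X$.

For the lower bound, the free group $F_2$ is a Zariski dense subgroup of $\mathrm{SL}_2$. So $E_d$ contains $\xi(F_2)$, which has order type $\omega^\omega$ by [FS, §4]. ∎

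### Proof of Theorem C

By Lemma 1 we may assume that $S$ is admissible. In this proof, implied constants depend on $S$.

By (7), the Cartan vectors of $S^{n+q}\cap\Gamma_0$ lie in a ball of radius $O(n)$ in a normed space of dimension $\nu$. This ball is covered by $O(n^\nu)$ sets of diameter $1$. By (2), there is $A\subset S^{n+q}\cap\Gamma_0$ with
$$\operatorname{diam}\kappa(A)\le1,\qquad|S^n|=O(n^\nu|A|).$$
The last assertion of Proposition 9, with $M$ independent of $n$, gives $|A|=O(e(S)^n)$. This proves the upper bound. The lower bound follows from submultiplicativity. ∎

## 8. Reductivity cannot be dropped

The following example uses the known link between the growth of affine groups and Mahler measure; see [BV].

**Proposition 10.** *The growth rates of the sets $\{1,a^{\pm1},b^{\pm1}\}\subset\mathrm{GL}_2(\mathbb R)$ do not form a well-ordered set.*

*Proof.* For $k\ge1$, let $\lambda_k$ be the root of $x^k(x^2-x-1)=1$ that exceeds the golden ratio. The $\lambda_k$ lie in $(1,2)$ and strictly decrease.

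On the unit circle, $|x^2-x-1|\ge1$. Apply Rouché's theorem to $x^k(x^2-x-1)-t$ and let $t\uparrow1$. This shows that all other conjugates of the algebraic integer $\lambda_k$ have modulus at most $1$.

Fix $\lambda=\lambda_k$. Let $a(x)=\lambda x$ and $b(x)=\lambda x+1$, viewed in $\mathrm{GL}_2(\mathbb R)$, and put $S=\{1,a^{\pm1},b^{\pm1}\}$. We show that $e(S)=\lambda$.

The positive words of length $n$ have translation parts $\sum_{i<n}\epsilon_i\lambda^i$ with $\epsilon_i\in\{0,1\}$. Since $\lambda<2$, induction shows that consecutive values differ by at most $1$. Hence $|S^n|\ge\lambda^{n-1}$.

Conversely, every element of $S^n$ has the form $x\mapsto\lambda^rx+\lambda^{-s}P(\lambda)$ with $|r|\le n$ and $0\le s\le n$. Here $P\in\mathbb Z[x]$ has degree at most $n$, and the absolute values of its coefficients sum to at most $n$. So $|P(\lambda)|\le n\lambda^n$, and the other conjugates of $P(\lambda)$ have modulus at most $n$. Counting points of the lattice $\mathbb Z[\lambda]$ in its Minkowski embedding gives $|S^n|\le(n+1)^{O_\lambda(1)}\lambda^n$. ∎
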